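\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Span}{\operatorname{span}}
\let\eps\varepsilon
\def\F{\mathcal{F}}
\def\H{\mathbb{H}}
\def\N{\mathbb{N}}
\def\cN{\mathcal{N}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\S{\mathcal{S}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\Z{\mathbb{Z}}
\def\<{\langle}
\def\>{\rangle}
\def\0{\mathbf{0}}

\title[The exponent of the critical probability]{The exponent of the critical probability for monotone cellular automata}
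\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Balister, Bollob\'as, Morris and Smith proved that a monotone cellular automaton of resistance $r \le d$ has critical probability $(\log_{(r-1)} n)^{-\Theta(1)}$ on $\Z_n^d$, where the implicit constants depend on the automaton. In this paper we determine the exponent, for every such automaton, up to a factor that depends only on $d$. It is of order $1/\alpha$, where $\alpha$ is a combinatorial parameter that we call the difficulty.

We also show that the largest difficulty of an automaton of radius $R$ and resistance $r$ is of order $R^{(d-r+1)^2}$. This gives the optimal dependence of the exponent on the range of the interaction. Our upper bounds are proved from scratch, using droplets that are zonotopes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A metastable lattice system usually leaves its initial phase when a large enough `droplet' of the new phase forms and then spreads. Monotone cellular automata are the simplest systems in which this can be studied, and estimates for them are a standard ingredient in the analysis of Ising and kinetically constrained dynamics (see, e.g.,~\cite{CMRT,FSS}). Balister, Bollob\'as, Morris and Smith~\cite{BBMSupper,BBMSlower} showed that the length scale at which droplets appear is a tower of exponentials, and they found the height of the tower. In this paper we find the exponent at the top of the tower, up to a factor that depends only on the dimension.

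We work with the general model of Bollob\'as, Smith and Uzzell~\cite{BSU}.

\begin{definition}
A $d$-dimensional \emph{update family} is a finite set $\U$ whose members, called \emph{rules}, are finite non-empty subsets of $\Z^d \setminus \{\0\}$. Its \emph{radius} is the largest Euclidean norm of an element of a rule. Starting from a set $A_0 = A$ of \emph{infected} sites in $\Z^d$ or in the torus $\Z_n^d$, put
\[
A_{t+1} := A_t \cup \big\{ x : x + X \subset A_t \text{ for some } X \in \U \big\}.
\]
The \emph{closure} of $A$ is $[A]_\U := \bigcup_{t \ge 0} A_t$.
\end{definition}

A set is \emph{$p$-random} if it contains each site independently with probability $p$. The \emph{critical probability} $p_c(\Z_n^d,\U)$ is the infimum of those $p$ for which a $p$-random set $A \subset \Z_n^d$ satisfies $[A]_\U = \Z_n^d$ with probability at least $1/2$. We write $\log_{(r)}$ and $\exp_{(r)}$ for the $r$-fold iterates of $\log$ and $\exp$.

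The classical example is the $r$-neighbour model $\cN_r^d$ of Chalupa, Leath and Reich~\cite{CLR}, in which a site becomes infected once $r$ of its nearest neighbours are. By the work of Aizenman and Lebowitz~\cite{AL}, Schonmann~\cite{Sch}, Cerf and Cirillo~\cite{CC} and Cerf and Manzo~\cite{CM}, its critical probability has order $(\log_{(r-1)} n)^{-(d-r+1)}$ for $2 \le r \le d$. Sharp thresholds were found in~\cite{BBDM,Hol}. General two-dimensional families were classified in~\cite{BBPS,BSU}. For the critical ones, Bollob\'as, Duminil-Copin, Morris and Smith~\cite{BDMS} defined an integer $\alpha$, the difficulty, and determined $p_c$ up to a constant factor; in particular, $p_c = (\log n)^{-1/\alpha + o(1)}$.

For general $d$, Balister, Bollob\'as, Morris and Smith assigned to each family a \emph{resistance} $r = r(\U) \in \{1,\dots,d+1\}$, whose definition we recall in Section~\ref{sec:alpha}. The family is supercritical if $r = 1$, critical if $2 \le r \le d$, and subcritical if $r = d+1$. Subcritical families have positive critical probability on $\Z^d$~\cite{BBMSsub,HS}. The main theorem of~\cite{BBMSupper} states that if $r \le d$, then
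\begin{equation}\label{eq:BBMS}
p_c\big( \Z_n^d,\U \big) \le \bigg( \frac{1}{\log_{(r-1)} n} \bigg)^{\eps(\U)}
\end{equation}
for some $\eps(\U) > 0$ and all large $n$. The value of $\eps(\U)$ is not made explicit, and the authors note that it is far from optimal. The corresponding lower bound for critical families~\cite{BBMSlower} has exponent $d - 1 + o(1)$, whatever the family.

We shall define the \emph{difficulty} $\alpha(\U) \in \N$ of any family with $r(\U) \le d$ (see Definition~\ref{def:alpha}). Informally, it is the number of distant infected sites that a half-space must be allowed to use in order for the resistance to drop. Our main result is that it controls the exponent from both sides.

\begin{theorem}\label{thm:main}
For each $d \in \N$ there exists $C = C(d) > 0$ such that the following holds. If\/ $\U$ is a $d$-dimensional update family with resistance $r \le d$ and difficulty $\alpha$, then
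\[
\bigg( \frac{1}{\log_{(r-1)} n} \bigg)^{C/\alpha} \le \, p_c\big( \Z_n^d,\U \big) \le \bigg( \frac{1}{\log_{(r-1)} n} \bigg)^{1/(C\alpha)}
\]
for all sufficiently large $n$.
\end{theorem}

Our second theorem says how large the difficulty can be.

\begin{theorem}\label{thm:radius}
Let $1 \le r \le d$ and $R \in \N$. The maximum of $\alpha(\U)$ over all $d$-dimensional update families with resistance $r$ and radius at most $R$ is
\[
\Theta\big( R^{(d-r+1)^2} \big),
\]
where the implicit constants depend only on $d$.
\end{theorem}

Thus~\eqref{eq:BBMS} holds for every family of radius at most $R$ with
\[
\eps(\U) = c(d) \cdot R^{-(d-r+1)^2},
\]
and for all $d$, $r$ and $R$ this is best possible up to the value of $c(d)$. When $d = r = 2$, a linear bound on the difficulty of~\cite{BDMS} was observed by Hartarsky and Mezei~\cite{HM}.

The authors of~\cite{BBMSupper} raised the problem of finding the exponent of an arbitrary family. Theorem~\ref{thm:main} does this only up to the factor $C(d)$, which we have not tried to optimize. Some such factor is unavoidable in a statement involving only $d$, $r$ and $\alpha$. For example, $\cN_1^d$ and $\{\{e_1\}\}$ both have $r = \alpha = 1$, and their critical probabilities are $n^{-d+o(1)}$ and $n^{-1+o(1)}$. Moreover, it is announced in~\cite{BBMSupper} that the exact exponent is uncomputable when $r < d$.

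In Section~\ref{sec:alpha} we define the difficulty, and in Section~\ref{sec:outline} we state the two halves of Theorem~\ref{thm:main} and outline their proofs. The upper bound is proved in Sections~\ref{sec:zonotopes}--\ref{sec:upper}, the lower bound in Section~\ref{sec:lower}, and Theorem~\ref{thm:radius} in Section~\ref{sec:radius}. We use no theorem from~\cite{BBMSupper}, so we also obtain a short new proof of~\eqref{eq:BBMS}. The lower bound uses the main theorem of~\cite{BBMSlower}, which is stated below as Theorem~\ref{thm:BBMSlower}.

\section{The difficulty of an update family}\label{sec:alpha}

In this section we first express the resistance in terms of a peeling operation that makes sense for arbitrary subsets of $\R^d$, and then use it to define $\alpha(\U)$.

Throughout the paper, $\U$ is a $d$-dimensional update family of radius at most $R \in \N$. Closures are taken in $\Z^d$ unless we say otherwise, we write $[A]$ for $[A]_\U$, and a \emph{site} is an element of $\Z^d$. Let $B(a,t) \subset \R^d$ be the closed Euclidean ball with centre $a$ and radius $t$, and let $B_t := B(\0,t) \cap \Z^d$. For $u \in \R^d$, set
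\[
\H_u := \big\{ x \in \Z^d : \< x,u \> < 0 \big\}.
\]
We allow $u = \0$, in which case $\H_u = \emptyset$. The \emph{stable cone} of $\U$ is
\[
\S = \S(\U) := \big\{ u \in \R^d : X \not\subset \H_u \text{ for every } X \in \U \big\}.
\]
It is a finite union of closed polyhedral cones, and $[\H_u] = \H_u$ for every $u \in \S$.

\begin{definition}\label{def:peel}
Let $\T \subset \R^d$. A point $u \in \T$ is a \emph{peak} of $\T$ if there exists $w \ne \0$ such that $\< v - u, w \> \le 0$ for all $v \in \T$ sufficiently close to $u$. Let $\T'$ be obtained from $\T$ by removing all of its peaks. Set $\T^{(0)} := \T$ and $\T^{(i+1)} := (\T^{(i)})'$, and define
\[
r(\T) := \min\big\{ i \ge 0 : \0 \notin \T^{(i)} \big\} \in \{0,1,\dots,\infty\}.
\]
\end{definition}

If $\T_1 \subset \T_2$ then $\T_1' \subset \T_2'$, and hence $r(\T_1) \le r(\T_2)$. We use this without comment.

We now recall~\cite[Definition~2.4]{BBMSupper}, with subsets of spheres replaced by the cones over them. Let $\T \ni \0$ be a finite union of closed polyhedral cones in an $m$-dimensional Euclidean space. The \emph{link} of $\T$ at a non-zero point $u \in \T$ is
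\[
\T_u := \big\{ v \in u^\perp : u + \eta v \in \T \text{ for all small } \eta > 0 \big\}.
\]
Set $r^0(\T) := 1$, and for $m \ge 1$ set
\begin{equation}\label{eq:resistance}
r^m(\T) := 1 + \min_{w \ne \0} \, \max_{u \,:\, \< u,w \> > 0} r^{m-1}(\T_u),
\end{equation}
where a vector $u \notin \T$ contributes $0$ to the maximum. The resistance of $\U$ is $r(\U) := r^d(\S)$.

\begin{lemma}\label{lem:resistance}
We have $r(\S) = r(\U)$ if\/ $r(\U) \le d$, and $r(\S) = \infty$ otherwise.
\end{lemma}

\begin{proof}
We show by induction on $m$ that $r(\T) = r^m(\T)$ if $r^m(\T) \le m$, and that $r(\T) = \infty$ if $r^m(\T) = m+1$. When $m = 0$ there are no peaks, so $r(\T) = \infty$.

Let $m \ge 1$. Near a non-zero point $u \in \T$, the set $\T$ coincides with $\R u + \T_u$. Peeling is a local operation, and $(\R u + \T_u)^{(i)} = \R u + \T_u^{(i)}$, so $u \in \T^{(i)}$ if and only if $r(\T_u) > i$. The sets $\T^{(i)}$ are nested and invariant under dilations, so $\0 \notin \T^{(i+1)}$ if and only if $\T^{(i)}$ misses some open half-space $\{ u : \< u,w \> > 0\}$. It follows that $r(\cdot)$ satisfies the recursion~\eqref{eq:resistance}, which completes the induction.
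\end{proof}

The following example will be used several times. For $J \subset [d]$ and $s \ge 1$, let $\T(J,s)$ be the set of $u \in \R^d$ such that $u_i = 0$ for at least $s$ indices $i \in J$.

\begin{obs}\label{obs:coordinates}
If $1 \le s \le |J|$, then $r\big( \T(J,s) \big) = |J| - s + 1$.
\end{obs}

\begin{proof}
Near a point with exactly $s$ zeros in $J$, the set $\T(J,s)$ is a proper subspace, so such a point is a peak. A point with more zeros can be moved both ways along every coordinate axis without leaving $\T(J,s)$, so it is not a peak. Hence $\T(J,s)' = \T(J,s+1)$.
\end{proof}

We are now ready for the main definition of the paper.

\begin{definition}\label{def:alpha}
For an integer $j \ge 0$ and a real number $\lambda > 0$, let
\[
\S_{j,\lambda} := \Big\{ u \in \R^d : \0 \notin [ \H_u \cup Z ] \text{ for every } Z \subset \Z^d \setminus B_\lambda \text{ with } |Z| \le j \Big\}.
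\]
If $r(\U) \le d$, then the \emph{difficulty} of $\U$ is
\[
\alpha(\U) := \min\big\{ j : r(\S_{j,\lambda}) < r(\U) \text{ for every } \lambda > 0 \big\}.
\]
\end{definition}

The set $\S_{j,\lambda}$ is decreasing in $j$ and increasing in $\lambda$. Since $\S_{0,\lambda} = \S$, we have $\alpha(\U) \ge 1$. That $\alpha(\U)$ is finite is part of Theorem~\ref{thm:radius}, whose proof does not use Theorem~\ref{thm:main}. The idea of counting the extra sites that a half-space needs in order to grow comes from~\cite{BDMS}.

For example, the stable cone of $\cN_r^d$ is $\T([d],d-r+1)$. If $u$ has exactly $r-1$ non-zero coordinates and $u_i = 0$, then $\H_u$ and any one site of the axis $\R e_i$ infect the whole axis. So $\S_{1,\lambda} \subset \S'$ for every $\lambda$, and $\alpha(\cN_r^d) = 1$. For supercritical families, the difficulty is the nucleation number studied by Gravner and Griffeath~\cite{GG} for threshold growth.

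\begin{lemma}\label{lem:supercritical}
If\/ $r(\U) = 1$, then $\alpha(\U)$ is the least size of a set with infinite closure.
\end{lemma}

\begin{proof}
We have $r(\S_{j,\lambda}) = 0$ if and only if $[Z] \not\subset Z + B_\lambda$ for some $Z$ with $|Z| \le j$. If some such $Z$ has infinite closure, then this holds for every $\lambda$. Suppose that none does. We show by induction on $i \le j$ that there exists $\lambda_i$ such that $[Z] \subset Z + B_{\lambda_i}$ whenever $|Z| \le i$, the case $i = 0$ being trivial. If $Z$ is the union of two non-empty sets at distance greater than $2\lambda_{i-1} + 2R$, then no translate of a rule meets both of their closures, so $[Z]$ is the union of these closures. Up to translation there are only finitely many other sets $Z$ of size $i$, and each has finite closure.
\end{proof}

\section{The main theorems and an outline of the proofs}\label{sec:outline}

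We shall prove the upper bound in the following non-asymptotic form.

\begin{theorem}\label{thm:upper}
There exists $C = C(d)$ such that the following holds. Let\/ $\U$ have radius at most $R$, resistance $r \le d$ and difficulty $\alpha$. If\/ $0 < p \le 1/2$ and
\[
n \ge \exp_{(r-1)}\big( (R p^{-\alpha})^C \big),
\]
then a $p$-random subset of\/ $\Z_n^d$ has closure $\Z_n^d$ with probability at least $1 - \exp(-n^{1/C})$.
\end{theorem}

The lower bound is as follows.

\begin{theorem}\label{thm:lower}
There exists $C = C(d)$ such that if\/ $\U$ has resistance $r \le d$ and difficulty $\alpha$, then $p_c(\Z_n^d,\U) \ge (\log_{(r-1)} n)^{-C/\alpha}$ for all sufficiently large $n$.
\end{theorem}

Theorem~\ref{thm:main} follows on applying Theorem~\ref{thm:upper} with $p = (\log_{(r-1)} n)^{-1/(2C\alpha)}$.

\subsection{Easy directions}

Fix $p$ and $n$, and let $A$ be a $p$-random subset of $\Z^d$. The proof of Theorem~\ref{thm:upper} tracks a single quantity.

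\begin{definition}\label{def:easy}
For $u \in \R^d$ and $\Omega \subset \R^d$, set
\[
I(u,\Omega) := \big[ (A \cup \H_u) \cap \Omega \big] \qquad \text{and} \qquad f(u,\Omega) := \P\big( \0 \notin I(u,\Omega) \big).
\]
We say that $u$ is \emph{$(L,c)$-easy} if $f(u,B_\ell) \le \exp(-\ell^c)$ for every $L \le \ell \le n$.
\end{definition}

We shall see that every $u \notin \S_{\alpha,n}$ is easy at a scale $L$ that is polynomial in $Rp^{-\alpha}$. The main step, Proposition~\ref{prop:step}, says that each round of peeling costs one exponential. After $r-1$ rounds the vector $\0$ is easy, which is what we want.

\subsection{The growth mechanism}

As in~\cite{BBMSupper}, our droplets move forwards in a direction $w$ and slowly widen, and the widening is controlled by induction on the dimension of a face. There are two main differences.

The first is the shape of the droplets. In~\cite{BBMSupper} the directions of the faces are fixed, and each face is filled from the inside. We use the zonotope generated by all of $B_\ell$, where $\ell$ grows as $p \to 0$. Every site on its boundary has a whole half-ball of radius $\ell$ behind it, so there are no boundary effects, and Definition~\ref{def:easy} can be applied one site at a time. The zonotope has diameter $O(\ell^{d+1})$, which is why we lose only a factor depending on $d$. In two dimensions, the normals of the zonotope generated by the rules are the quasi-stable directions of~\cite{BSU}.

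The second is that the sets $\S_{j,\lambda}$ may become more complicated as $\lambda$ grows, so we cannot assume that $w$ is rational. We replace it by a rational cone containing it, and our droplets are thin neighbourhoods of a piece of the span of this cone.

\subsection{Small clusters}

For the lower bound we discard the clusters of fewer than $\alpha$ infected sites, as was done in two dimensions in~\cite{BDMS}. We compare what remains with an auxiliary family of resistance $r$ at density $p^{\Omega(\alpha)}$, and apply~\cite{BBMSlower} to that family. The effect of small clusters is controlled by the following lemma, which is in the spirit of~\cite{AL} and is used for both bounds.

\begin{lemma}\label{lem:local}
Let $j \ge 0$, $\lambda \ge R$ and $M := 4(j+1)\lambda$. Let $K,Z \subset \Z^d$, and suppose that every ball of radius $2M$ contains at most $j$ elements of $Z$. If\/ $[K \cup Z] \not\subset K \cup (Z + B_\lambda)$, then there is a site $x \notin K \cup (Z + B_\lambda)$ such that
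\[
x \in \big[ (K \cup Z) \cap (x + B_M) \big].
\]
\end{lemma}

\begin{proof}
Run the process from $K \cup Z$, and let $x \notin K \cup (Z + B_\lambda)$ be infected at the earliest possible time $t$. For $0 \le \rho \le M - R$, consider the annulus $\{ y : \rho < \|y - x\| \le \rho + R \}$. At most $j$ of the sets $z + B_\lambda$ with $z \in Z$ meet $x + B_M$, and each meets the annulus only for $\rho$ in an interval of length at most $3\lambda$. Since $M - R > 3j\lambda$, we can choose $\rho$ so that the annulus misses $Z + B_\lambda$. Every site of the annulus that is infected before time $t$ then lies in $K$. By induction on time, every site of $x + B_\rho$ that is infected by time $t$ lies in the closure of $(K \cup Z) \cap (x + B_M)$.
\end{proof}

\section{Zonotopes and rational directions}\label{sec:zonotopes}

This section contains the three geometric lemmas that we need. For a finite set $Y \subset \Z^d$, define the zonotope
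\[
P(Y) := \bigg\{ \sum_{y \in Y} s_y y \,:\, 0 \le s_y \le 2 \bigg\}.
\]
For $u \in \R^d$ and $\ell \ge 1$, set
\[
Y_\ell(u) := B_\ell \cap u^\perp, \qquad V_\ell(u) := \Span Y_\ell(u) \qquad \text{and} \qquad P_\ell(u) := P\big( Y_\ell(u) \big).
\]
Let $D = D(d)$ be a sufficiently large constant. In particular, for every $\ell \ge 2$,
\begin{equation}\label{eq:size}
\0 \in P_\ell(u) \subset V_\ell(u) \cap B(\0,\ell^D).
\end{equation}
Note also that for any $u$, $v$ and $\ell$, and all sufficiently small $\eta > 0$,
\begin{equation}\label{eq:tilt}
\H_{u + \eta v} \cap B_\ell = \big( \H_u \cap B_\ell \big) \cup \big( \H_v \cap Y_\ell(u) \big) \quad \text{and} \quad Y_\ell(u + \eta v) = Y_\ell(u) \cap v^\perp.
\end{equation}

\subsection{Two orderings}

The first lemma will be used for forwards growth.

\begin{lemma}\label{lem:sweep}
Let $P$ be a translate of $P(Y)$, and let $\Delta$ be a convex polytope containing $\0$. The sites of $P + \Delta$ can be ordered so that, for each of them with $x \notin P$, there exists $v \in \R^d$ with the following properties:
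\begin{itemize}
\item[$(a)$] $\< z,v \> > 0$ for some $z \in \Delta$;
\item[$(b)$] every element of $x + (\H_v \cap Y)$ lies in $P + \Delta$ and precedes $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P = a + P(Y)$. For $x \in P + \Delta$, let $t(x) \in [0,1]$ be minimal such that $x \in P + t(x) \Delta$. Let $\psi(x)$ be the largest number of coefficients $s_y \in (0,2)$ in a representation
\begin{equation}\label{eq:rep}
x = a + \sum_{y \in Y} s_y y + t(x) z, \qquad 0 \le s_y \le 2, \quad z \in \Delta.
\end{equation}
Order the sites by increasing $t$, then by decreasing $\psi$, and break other ties arbitrarily.

Let $h_P$ and $h_\Delta \ge 0$ be the support functions of $P$ and $\Delta$. We can cover $\R^d$ by finitely many polyhedral cones on each of which both are linear. So there is a finite set of vectors $v$ such that, for every $t \ge 0$, the polytope $P + t\Delta$ is defined by the inequalities
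\[
\< x,v \> \le h_P(v) + t \cdot h_\Delta(v).
\]
If $x \notin P$ then $t(x) > 0$. By minimality, one of these inequalities with $h_\Delta(v) > 0$ is an equality when $t = t(x)$. This $v$ satisfies~$(a)$.

Take a representation~\eqref{eq:rep} that attains $\psi(x)$, and let $y \in \H_v \cap Y$. The equality forces $s_y = 0$. Replacing $s_y$ by $1$ shows that $x + y \in P + t(x)\Delta$, and that if $t(x+y) = t(x)$ then $\psi(x+y) > \psi(x)$. This proves~$(b)$.
\end{proof}

The second lemma will be used for sideways growth.

\begin{lemma}\label{lem:widen}
Let $W \subset \R^d$ be a subspace, and set $\phi(x) := \dist(x, P(Y) + W)$. Suppose that $\phi(x) > 0$, let $z$ be the point of $P(Y) + W$ nearest to $x$, and set $v := x - z$. Then $v \in W^\perp$, and $\phi(x+y) < \phi(x)$ for every $y \in Y + W$ with $\< y,v \> < 0$.
\end{lemma}

\begin{proof}
The point $z$ maximizes $\< \cdot\,, v \>$ on the closed convex set $P(Y) + W$, so $v \in W^\perp$. Since $\phi$ is invariant under translations by $W$, we may assume that $y \in Y$. By maximality, $s_y = 0$ in any representation of $z$, so $z + y \in P(Y) + W$. This point is at distance $\phi(x)$ from $x + y$. It is not the nearest point to $x+y$, because it does not maximize $\< \cdot\,, v \>$.
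\end{proof}

\subsection{A rational cone in which to grow}

Say that two vectors lie in the same \emph{$\ell$-cell} if their inner products with each element of $B_\ell$ have the same sign in $\{-1,0,1\}$. The $\ell$-cell of $u$ is a relatively open subset of $V_\ell(u)^\perp$, and its closure is a pointed polyhedral cone. Each extreme ray of this cone is perpendicular to $d-1$ linearly independent elements of $B_\ell$, and so is parallel to their cross product. Hence the cone is generated by elements of $B_{\ell^d}$.

The next lemma plays the role of~\cite[Lemma~5.1]{BBMSupper}.

\begin{lemma}\label{lem:cone}
Let $w \ne \0$. For $\ell \ge 2$, let\/ $\Gamma_\ell$ be the closure of the $\ell^d$-cell of $w$, and let $W_\ell := \Span \Gamma_\ell$. These sets contain $w$, are decreasing in $\ell$, and have the following properties.
\begin{itemize}
\item[$(a)$] If $\< z,v \> > 0$ for some $z \in \Gamma_\ell$, then $\H_{v'} \cap B_\ell \subset \H_v$ for some $v'$ with $\< v',w \> > 0$.
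\item[$(b)$] Every point of $W_\ell$ is within distance $\ell^D$ of\/ $W_\ell \cap \Z^d$.
\item[$(c)$] For each $S > 0$ there is a convex polytope $\Delta \subset \Gamma_\ell$ of diameter at most $S \ell^D$ that contains both $\0$ and a ball of $W_\ell$ of radius $S$.
\end{itemize}
\end{lemma}

\begin{proof}
The first two assertions are immediate. For~$(a)$, write $v$ as a non-negative combination of elements of $B_{\ell^d}$ that lie in the closure of its $\ell$-cell. One of them, $v'$, satisfies $\< z,v' \> > 0$. Since $z \in \Gamma_\ell$, it follows that $\< w,v' \> > 0$. Similarly, if $y \in B_\ell$ and $\< y,v' \> < 0$, then $\< y,v \> < 0$.

The cone $\Gamma_\ell$ is generated by integer vectors of length at most $\ell^{d^2}$. Choosing a basis of $W_\ell$ from among them gives~$(b)$. The parallelepiped spanned by this basis has volume at least $1$, and its facets have volume at most $\ell^{d^3}$. It therefore contains a ball of $W_\ell$ of diameter $\ell^{-d^3}$, and a dilation gives~$(c)$.
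\end{proof}

\section{Growing a droplet}\label{sec:growth}

The aim of this section is to prove the following proposition. It is important that its constants do not depend on $\U$ or on $\T$.

\begin{prop}\label{prop:step}
For each $0 < c \le 1$ there exist $C \ge 1$ and $0 < c' \le c$, depending only on $c$ and $d$, such that the following holds. Let $\T \subset \R^d$ and $L \ge \max\{ C, \log(1/p) \}$. If every $u \notin \T$ is $(L,c)$-easy, then every $u \notin \T'$ is $\big( \exp(L^C), c' \big)$-easy.
\end{prop}

Set $\kappa := 12dD^2/c$, and let $C \ge \kappa^{d^2}$ be sufficiently large. We shall often use the fact that $L$ is large in terms of $c$ and $d$. We may assume that $n \ge \exp(L^C)$, since otherwise there is nothing to prove.

Fix a unit vector $w$, and let $\Gamma_\ell$ and $W_\ell$ be as in Lemma~\ref{lem:cone}. Say that $u \in \R^d$ is \emph{exposed} if every $v$ sufficiently close to $u$ with $\< v - u, w \> > 0$ is $(L,c)$-easy. Each peak of $\T$ is exposed for some choice of $w$, so it suffices to show that exposed vectors are $(\exp(L^C),c')$-easy. Note that
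\begin{equation}\label{eq:inherit}
\text{if $u$ is exposed and $\< v,w \> = 0$, then $u + \eta v$ is exposed for all small $\eta$.}
\end{equation}

\subsection{Forwards growth}

We first show that an infected zonotope is likely to spread in the directions of $\Gamma_\ell$.

\begin{lemma}\label{lem:forwards}
Let $u$ be exposed, and let $L \le \ell \le n$.
\begin{itemize}
\item[$(a)$] If\/ $W_\ell \not\subset V_\ell(u)$, then $f(u,B_\ell) \le e^{-\ell^c}$.
\item[$(b)$] Suppose that $W_\ell \subset u^\perp$. Let $P = b + P_\ell(u)$ with $b \in W_\ell$, let $\Delta \subset \Gamma_\ell$ be a convex polytope containing $\0$, and let $\Omega \supset P + \Delta + B_\ell$. Then there is an increasing event, of probability at least $1 - |(P + \Delta) \cap \Z^d| \cdot e^{-\ell^c}$, on which
\[
P \cap \Z^d \subset I(u,\Omega) \qquad \Rightarrow \qquad (P + \Delta) \cap \Z^d \subset I(u,\Omega).
\]
\end{itemize}
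\end{lemma}

\begin{proof}
Suppose that $\< z,v \> > 0$ for some $z \in \Gamma_\ell$, and let $v'$ be given by Lemma~\ref{lem:cone}$(a)$. For small $\eta > 0$ the vector $u + \eta v'$ is $(L,c)$-easy, and by~\eqref{eq:tilt},
\[
\H_{u + \eta v'} \cap B_\ell \subset \H_u \cup \big( \H_v \cap Y_\ell(u) \big).
\]
If $x \in u^\perp$ is a site then $x + \H_u = \H_u$, so the increasing event
\begin{equation}\label{eq:onesite}
x \in \Big[ \big( (A \cup \H_u) \cap (x + B_\ell) \big) \cup \big( x + (\H_v \cap Y_\ell(u)) \big) \Big]
\end{equation}
has probability at least $1 - e^{-\ell^c}$.

For~$(a)$, choose $z \in \Gamma_\ell \setminus V_\ell(u)$, and let $v$ be its component perpendicular to $V_\ell(u)$. Then $\< z,v \> > 0$ and $\H_v \cap Y_\ell(u) = \emptyset$, so~\eqref{eq:onesite} with $x = \0$ gives the claim.

For~$(b)$, note that $P + \Delta \subset u^\perp$, and apply Lemma~\ref{lem:sweep} with $Y = Y_\ell(u)$. Consider the event that~\eqref{eq:onesite} holds for every site $x \in (P + \Delta) \setminus P$, with $v$ as given by that lemma. On this event the implication follows by induction along the ordering, since $I(u,\Omega)$ is its own closure.
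\end{proof}

The next lemma says that if a droplet has a reasonable chance of forming, then one is likely to form somewhere behind the origin and to travel to it.

\begin{lemma}\label{lem:transport}
Let $u$ be exposed, let $L \le \ell \le n$ with $W_\ell \subset u^\perp$, and let $\ell^D \le t \le T/10$. Let $\Omega \supset B(\0,2\ell^D)$ be invariant under translations by $\R w$. If
\[
\P\Big( \big( a + P_\ell(u) \big) \cap \Z^d \subset I\big( u, \Omega \cap B(a,t) \big) \Big) \ge q
\]
for every $a \in \R w$, then
\[
f(u, \Omega \cap B_T) \le \exp\Big( - \frac{qT}{10t} \Big) + (3T)^{d+1} e^{-\ell^c}.
\]
\end{lemma}

\begin{proof}
Set $N := \lfloor T/(5t) \rfloor \ge T/(10t)$, and $a_i := -3itw$ for $i \in [N]$. The balls $B(a_i,t)$ are disjoint, so with probability at least $1 - e^{-qN}$ the event in the statement occurs for some $a = a_i$. Let $\Delta_i$ be the segment from $\0$ to $3itw$. By~\eqref{eq:size}, the set $a_i + P_\ell(u) + \Delta_i$ contains $\0$, and its sum with $B_\ell$ lies in $\Omega \cap B(\0,T)$. Now apply Lemma~\ref{lem:forwards}$(b)$ for each $i$, and take a union bound.
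\end{proof}

\subsection{Nucleation}

The next lemma is the main step in the proof of the proposition.

\begin{lemma}\label{lem:nucleation}
There exists $T$ with $L^D \le T \le \exp(L^C/2)$ such that $f(u,B_T) \le T^{-3d}$ for every exposed $u$.
\end{lemma}

We first choose a range of scales on which $W_\ell$ does not change. These subspaces are nested and non-zero, so they agree at two consecutive scales among $L^{\kappa^{di}}$, $0 \le i \le d$. We may therefore fix a subspace $W$ and numbers
\[
L \le \ell_0 < \dots < \ell_d \le L^C, \qquad \text{where } \ell_m = \ell_{m-1}^{\,\kappa},
\]
such that $W_\ell = W$ for all $\ell_0 \le \ell \le \ell_d$. Set
\[
T_m := \exp\big( \ell_m^{c/2} \big) \qquad \text{and} \qquad \Omega_m := \big\{ x \in \R^d : \dist(x,W) \le \ell_m^{2D} \big\}.
\]
Lemma~\ref{lem:nucleation}, with $T = T_d$, follows from the case $m = d$ of the following claim.

\begin{claim}\label{clm:nucleation}
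Let $0 \le m \le d$. If $u$ is exposed and $\dim V_{\ell_m}(u) \le m$, then
\[
f\big( u, \Omega_m \cap B_{T_m} \big) \le T_m^{-3d}.
\]
\end{claim}

\begin{proof}
We use induction on $m$. Set $V := V_{\ell_m}(u)$. If $W \not\subset V$, which is always so when $m = 0$, then we are done by Lemma~\ref{lem:forwards}$(a)$ at scale $\ell_m$. So assume that $m \ge 1$ and $W \subset V \subset u^\perp$, and set
\[
\ell := \ell_{m-1}^{3D} \le \ell_m, \qquad P := P_\ell(u) \subset V \qquad \text{and} \qquad \tau := T_{m-1}.
\]
Since $L$ is large, $\tau$ exceeds each of the fixed powers of $\ell_m$ that appear below. Fix $a \in \R w \subset W$, and let $I := I( u, \Omega_m \cap B(a,\tau^2) )$. We shall show that
\begin{equation}\label{eq:aim}
\P\Big( \big( a + P_{\ell_m}(u) \big) \cap \Z^d \subset I \Big) \ge T_m^{-1/4}.
\end{equation}
This suffices: since $\tau^2 \le T_m^{1/4}$, Lemma~\ref{lem:transport} at scale $\ell_m$, with $t = \tau^2$, then gives
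\[
f\big( u, \Omega_m \cap B_{T_m} \big) \le \exp\big( - T_m^{1/2} / 10 \big) + (3T_m)^{d+1} e^{-\ell_m^c} \le T_m^{-3d}.
\]

To prove~\eqref{eq:aim}, we divide the relevant sites into layers. Set
\[
\phi(x) := \dist(x,P + W) \qquad \text{and} \qquad Q := \big\{ x \in V \cap \Z^d : \phi(x) \le \ell_m^D \big\}.
\]
Each $x \in Q$ is within distance $2\ell_m^D$ of $W$. By Lemma~\ref{lem:cone}$(b)$, it is therefore congruent modulo $W$ to a site of norm at most $3\ell_m^D$. So the values of $\phi$ on $Q$ can be listed as $0 = \phi_0 < \dots < \phi_N$, with $N \le (7\ell_m^D)^d$. For $0 \le i \le N$, define
\[
Q_i := \big\{ x \in Q : \phi(x) = \phi_i \text{ and } \|x - a\| \le (N + 1 - i)\tau \big\}.
\]
By~\eqref{eq:size}, every site of $a + P_{\ell_m}(u)$ lies in some $Q_i$. We shall infect $Q_0$ by forwards growth from a seed, and then the other layers in turn.

\medskip\noindent\emph{The first layer.}
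Apply Lemma~\ref{lem:cone}$(c)$ at scale $\ell$ with $S := (N+2)\tau$, and choose $b \in W$ such that $b + \Delta \supset W \cap B(a,S)$. Then
\[
Q_0 \subset b + P + \Delta \qquad \text{and} \qquad b + P + \Delta + B_\ell \subset \Omega_m \cap B(a,\tau^2).
\]
Let $E_0$ be the event that $(b + P) \cap \Z^d \subset A$. By Lemma~\ref{lem:forwards}$(b)$, there is an increasing event $E_1$, with
\[
\P(E_1) \ge 1 - (3\tau^2)^d e^{-\ell^c} \ge 3/4,
\]
such that $Q_0 \subset I$ on $E_0 \cap E_1$.

\medskip\noindent\emph{The other layers.}
Let $x \in Q_i$ with $i \ge 1$, and let $v$ be given by Lemma~\ref{lem:widen}. Then $v$ is a non-zero element of $V \cap W^\perp$. Set $u' := u + \eta v$, where $\eta > 0$ is sufficiently small. By~\eqref{eq:inherit}, $u'$ is exposed. By~\eqref{eq:tilt}, $V_{\ell_{m-1}}(u')$ is contained in $V \cap v^\perp$, and so has dimension at most $m-1$. Writing $\Pi := \Omega_{m-1} \cap B_\tau$, the induction hypothesis shows that the increasing event
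\begin{equation}\label{eq:side}
x \in \Big[ \big( A \cup (x + \H_{u'}) \big) \cap (x + \Pi) \Big]
\end{equation}
has probability at least $1 - \tau^{-3d}$. Let $E_2$ be the event that~\eqref{eq:side} holds for all $x \in Q_1 \cup \dots \cup Q_N$. Then $\P(E_2) \ge 1 - (3\tau^2)^d \tau^{-3d} \ge 3/4$.

We next check which sites are used in~\eqref{eq:side}. We have $x + \Pi \subset \Omega_m \cap B(a,\tau^2)$, and we claim that
\begin{equation}\label{eq:earlier}
x + (\H_{u'} \cap \Pi) \subset \H_u \cup Q_0 \cup \dots \cup Q_{i-1}.
\end{equation}
Indeed, let $y \in \H_{u'} \cap \Pi$. If $y \in \H_u$ then $x + y \in \H_u$. Otherwise $y \in u^\perp$ and $\< y,v \> < 0$, by~\eqref{eq:tilt}. By Lemma~\ref{lem:cone}$(b)$, the distance from $y$ to $W \cap \Z^d$ is at most $\ell_{m-1}^{2D} + \ell_0^D \le \ell$, so $y \in Y_\ell(u) + W \subset V$. Hence $\phi(x+y) < \phi(x)$, by Lemma~\ref{lem:widen}. Since $\|y\| \le \tau$, this proves~\eqref{eq:earlier}.

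\medskip
It follows by induction on $i$ that on $E_0 \cap E_1 \cap E_2$ we have $Q_i \subset I$ for every $i$. These three events are increasing, so Harris's inequality~\cite{Harris} gives
\[
\P(E_0 \cap E_1 \cap E_2) \ge \tfrac{1}{2} \cdot p^{(3\ell^D)^d} \ge \exp\big( - \ell_{m-1}^{5dD^2} \big) \ge T_m^{-1/4}.
\]
Here we used $\log(1/p) \le \ell_{m-1}$ and $T_m = \exp( \ell_{m-1}^{6dD^2} )$. This proves~\eqref{eq:aim}.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:step}}

It remains to pass from one scale to all larger scales.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $u$ be exposed. We claim that if $L^D \le t \le n$, then
\begin{equation}\label{eq:boost}
f(u,B_t) \le t^{-3d} \qquad \Rightarrow \qquad f(u,B_{t^2}) \le \exp\big( - t^{c/(2D)} \big) \le t^{-6d}.
\end{equation}
Set $\ell := t^{1/D}$. By Lemma~\ref{lem:forwards}$(a)$, we may assume that $W_\ell \subset V_\ell(u)$. For each $a \in \R w$, the set $a + P_\ell(u)$ then lies in $u^\perp \cap B(a,t)$. It contains at most $(3t)^d$ sites, and each fails to lie in $I(u,B(a,2t))$ with probability at most $f(u,B_t)$. So Lemma~\ref{lem:transport} applies with $\Omega = \R^d$, $q = 1/2$, $T = t^2$ and $2t$ in place of $t$. It gives
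\[
f(u,B_{t^2}) \le e^{-t/40} + (3t^2)^{d+1} \exp\big( - t^{c/D} \big),
\]
and~\eqref{eq:boost} follows.

Now let $T$ be given by Lemma~\ref{lem:nucleation}, and let $\exp(L^C) \le s \le n$. Choose $i \ge 0$ such that $t := T^{2^i}$ satisfies $t^2 \le s < t^4$. Iterating~\eqref{eq:boost}, we obtain
\[
f(u,B_s) \le f(u,B_{t^2}) \le \exp\big( - s^{c/(8D)} \big).
\]
The proposition therefore holds with $c' = c/(8D)$.
\end{proof}

\section{The proof of Theorem~\ref{thm:upper}}\label{sec:upper}

To start the induction we need the following lemma. Definition~\ref{def:alpha} provides a single set $Z$, of uncontrolled diameter. The point is to produce many disjoint sets in $B_\ell$ that do the same job.

\begin{lemma}\label{lem:base}
If $j \ge 1$ and $L \ge (16Rj^3p^{-j})^2$, then every $u \notin \S_{j,n}$ is $(L,1/2)$-easy.
\end{lemma}

\begin{proof}
Let $L \le \ell \le n$. If $u \notin \S$ then $f(u,B_\ell) = 0$, so assume that $u \in \S$. Set $\lambda := \ell/(8j+8) \ge R$, so that $M = \ell/2$ in Lemma~\ref{lem:local}. Since $u \notin \S_{j,\lambda}$, that lemma, with $K = \H_u$, gives a site $x \notin \H_u$ and a set $Z \subset x + (B_M \setminus B_\lambda)$ with $|Z| \le j$, such that $x$ is infected in the process started from $(\H_u \cup Z) \cap (x + B_M)$.

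We trace this infection backwards, starting from $x_0 := x$. Suppose that $x_i \notin \H_u$ is infected and $\|x_i - x\| \le \lambda$. Then $x_i$ was not infected initially, so it was infected using some rule $X$. Since $u \in \S$, there exists $y \in X$ with $\< y,u \> \ge 0$. The site $x_{i+1} := x_i + y$ lies outside $\H_u$, and was infected before $x_i$. In this way we find at least $\lambda/R$ distinct infected sites $x_i \notin \H_u$ within distance $\lambda$ of $x$.

For each of them, $\H_u - x_i \subset \H_u$ and $x + B_M \subset x_i + B_\ell$. Hence $\0 \in I(u,B_\ell)$ whenever $Z - x_i \subset A$. Each of the sets $Z - x_i$ meets at most $j^2$ of these sets, so we can choose at least $\lambda/(Rj^2) \ge \ell/(16Rj^3)$ that are pairwise disjoint. Thus
\[
f(u,B_\ell) \le \exp\bigg( - \frac{p^j \ell}{16Rj^3} \bigg) \le \exp\big( - \ell^{1/2} \big). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
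Set $\T := \S_{\alpha,n}$, so that $\0 \notin \T^{(r-1)}$ by Definition~\ref{def:alpha}. Let $L_0 := (Rp^{-\alpha})^{C_0}$, where $C_0 = C_0(d)$ is sufficiently large. Since $p \le 1/2$, Lemma~\ref{lem:base} shows that every $u \notin \T$ is $(L_0,1/2)$-easy. Applying Proposition~\ref{prop:step} $r-1$ times, we find that $\0$ is $(L_{r-1},c)$-easy, where $L_i := \exp(L_{i-1}^{C_i})$, and where $c > 0$ and the $C_i$ depend only on $d$.

For any $k \ge 1$ we have $L_i^k \le \exp(L_{i-1}^{C_i + k})$. So if $C = C(d)$ is large enough, then
\[
3L_{r-1} \le \exp_{(r-1)}\big( (Rp^{-\alpha})^C \big) \le n,
\]
and therefore
\[
\P\big( \0 \notin [A \cap B_{n/3}] \big) = f(\0,B_{n/3}) \le \exp\big( - (n/3)^c \big).
\]
The projection from $\Z^d$ to $\Z_n^d$ is injective on $B_{n/3}$, and maps the closure of a set into the closure of its image. The probability that some site of the torus is never infected is thus at most $n^d \exp( - (n/3)^c )$. This is at most $\exp(-n^{1/C})$, since $n \ge 2^C$.
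\end{proof}

\section{The proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We shall use the following theorem of Balister, Bollob\'as, Morris and Smith. What matters for us is that its exponent does not depend on the family.

\begin{theorem}[{\cite[Theorem~3.1]{BBMSlower}}]\label{thm:BBMSlower}
If $\F$ is a $d$-dimensional update family with resistance $r \in \{2,\dots,d\}$, then $p_c(\Z_n^d,\F) \ge (\log_{(r-1)} n)^{-(d-1+o(1))}$ as $n \to \infty$.
\end{theorem}

Let $\U$ have resistance $r \le d$ and difficulty $\alpha$, and set $j := \alpha - 1$. By Definition~\ref{def:alpha}, we may fix an integer $\lambda \ge \max\{R,d\}$ such that $\T := \S_{j,\lambda}$ satisfies $r(\T) \ge r$. Set $M := 4(j+1)\lambda$, and define
\[
\F := \big\{ X \subset B_M \setminus \{\0\} : X \not\subset \H_u \text{ for every } u \in \T \big\}.
\]
Since $\0 \in \T$, the rules of $\F$ are non-empty. Since $\T \subset \S(\U)$, we have $\U \subset \F$, and hence $\T \subset \S(\F) \subset \S(\U)$. By Lemma~\ref{lem:resistance}, it follows that $r(\F) = r$.

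The next lemma says that small clusters cannot help an $\F$-closed set to grow.

\begin{lemma}\label{lem:crumbs}
Let $K = [K]_\F \ne \Z^d$, and let $Z \subset \Z^d$ have at most $j$ elements in every ball of radius $2M$. Then $[K \cup Z]_\U \ne \Z^d$.
\end{lemma}

\begin{proof}
If $x \notin K$, then $(K - x) \cap B_M$ is not a rule of $\F$. So there exists $u \in \T$ such that
\begin{equation}\label{eq:halfball}
K \cap (x + B_M) \subset x + \H_u.
\end{equation}
We claim that $[K \cup Z]_\U \subset K \cup (Z + B_\lambda)$. If not, let $x$ be given by Lemma~\ref{lem:local}, and $u$ by~\eqref{eq:halfball}. Then $\0 \in [\H_u \cup Z']_\U$, where $Z' := (Z - x) \cap B_M$ has at most $j$ elements and misses $B_\lambda$. This contradicts $u \in \S_{j,\lambda}$.

Finally, take any site $x \notin K$. By~\eqref{eq:halfball}, one of the two sets $x \pm \{0,\dots,M\} e_1$ misses $K$. At most $j(2\lambda+1) < M$ of its elements lie in $Z + B_\lambda$, so $K \cup (Z + B_\lambda) \ne \Z^d$.
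\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We identify subsets of $\Z_n^d$ with periodic subsets of $\Z^d$, which is compatible with taking closures. Set $s := \lfloor M/(2d) \rfloor \ge 2$. Partition $\Z_n$ into intervals of between $s$ and $2s$ elements, and call a product of $d$ such intervals a \emph{block}. Each block has diameter at most $M$, and each ball of radius $2M$ meets at most $h := (18d)^d$ blocks. Set
\[
p := (\log_{(r-1)} n)^{-C/\alpha}, \qquad \text{where } C := (d+1) 2^d h,
\]
and let $A \subset \Z_n^d$ be $p$-random. Call a block \emph{heavy} if it contains at least $\alpha/h$ elements of $A$. The blocks of the torus are heavy independently, each with probability $O(p^{\alpha/h})$, where the implicit constant depends on $\U$. We can therefore couple $A$ with a $q$-random set $A' \subset \Z_n^d$, where
\[
q = O\big( p^{\alpha/(2^d h)} \big) = O\big( (\log_{(r-1)} n)^{-d-1} \big),
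\]
so that $A'$ contains all $2^d$ corners of every heavy block.

Set $K := [A']_\F$. We claim that $K$ contains every heavy block. Indeed, let $x$ be a site of such a block other than a corner, and let $X$ be the set of corners translated by $-x$. The convex hull of $X$ contains $\0$, so $X$ lies in no $\H_u$. Hence $X \in \F$ and $x \in K$.

It follows that $Z := A \setminus K$ has fewer than $\alpha$ elements in every ball of radius $2M$. By Lemma~\ref{lem:crumbs},
\[
\P\big( [A]_\U = \Z_n^d \big) \le \P\big( [A']_\F = \Z_n^d \big).
\]
If $r \ge 2$, then the right-hand side is less than $1/2$ for large $n$, by Theorem~\ref{thm:BBMSlower}. If $r = 1$, then it is at most $\P(A' \ne \emptyset) \le qn^d = o(1)$. In either case $p_c(\Z_n^d,\U) \ge p$.
\end{proof}

\section{The hardest families of a given radius}\label{sec:radius}

In this section we prove Theorem~\ref{thm:radius}. Set $k := d - r + 1$. Implicit constants depend only on $d$ unless we say otherwise.

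\subsection{An upper bound on the difficulty}

We first show that the surface of a small zonotope is enough to make a peak grow.

\begin{lemma}\label{lem:seed}
Let $u$ be a peak of $\S$, and let $m := \dim V_R(u)$. For every $\lambda > 0$, there is a set $Z \subset \Z^d \setminus B_\lambda$ with $|Z| = O(R^{m^2})$ such that $\0 \in [\H_u \cup Z]$.
\end{lemma}

\begin{proof}
Write $Y := Y_R(u)$ and $V := V_R(u)$, and let $w$ be as in Definition~\ref{def:peel}. If $\< v,w \> > 0$ then $u + \eta v \notin \S$ for small $\eta > 0$, so by~\eqref{eq:tilt} there is a rule
\begin{equation}\label{eq:rule}
X \subset \H_u \cup (\H_v \cap Y).
\end{equation}
Since $u \in \S$, no such $v$ lies in $V^\perp$. Hence $w \in V$.

Choose $t > 0$ so large that $P := P(Y) - tw$ misses $B_\lambda$, and let $\Delta$ be the segment from $\0$ to $tw$. Let $Z$ be the set of sites of $P$ within distance $R$ of its boundary in $V$. Order the sites of $P + \Delta \subset V$ using Lemma~\ref{lem:sweep}. For each of them with $x \notin P$, that lemma and~\eqref{eq:rule} give a rule $X$ such that every element of $x + X$ lies in $\H_u$, or lies in $Z$, or is an earlier site of $(P + \Delta) \setminus P$. So $[\H_u \cup Z]$ contains all sites of $(P + \Delta) \setminus P$, one of which is $\0$.

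To bound $|Z|$, note that $V$ projects injectively onto some $m$ coordinates. A ball of radius $2R$ therefore contains $O(R^m)$ sites of $V$, and in particular $|Y| = O(R^m)$. The zonotope $P$ lies in a ball of $V$ of radius $2R|Y|$, and the nearest-point map from the boundary of this ball onto the boundary of $P$ is $1$-Lipschitz. So the boundary of $P$ is covered by $O(|Y|^{m-1})$ balls of radius $R$. Hence $|Z| = O( |Y|^{m-1} R^m ) = O(R^{m^2})$.
\end{proof}

It remains to show that the peaks with $m > k$ do not affect the resistance.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:radius}]
The set $\S$ is a union of $R$-cells. A union of $R$-cells looks the same, up to translation, near any two points of the same cell, so each $\S^{(t)}$ is also a union of $R$-cells. Let $\Sigma_i$ be the union of the $R$-cells in $\S$ of dimension at most $i$, so that $\Sigma_{-1} = \emptyset$. The cell of $u$ has dimension $d - \dim V_R(u)$. So by Lemma~\ref{lem:seed}, there exists $j = O(R^{k^2})$ such that
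\begin{equation}\label{eq:skeleton}
\S_{j,\lambda} \subset \S' \cup \Sigma_{r-2}
\end{equation}
for every $\lambda$. We claim that for all $t,i \ge 0$,
\begin{equation}\label{eq:skeleton:peel}
\big( \S^{(t)} \cup \Sigma_i \big)' \subset \S^{(t+1)} \cup \Sigma_{i-1}.
\end{equation}
Indeed, suppose that $u \in \S^{(t)} \cup \Sigma_i$ does not lie in the right-hand side. Then $u$ is a peak of $\S^{(s)}$ for some $s \le t$. The cell of $u$ lies in $\S^{(s)}$ and has dimension at least $i$, and every other cell that comes arbitrarily close to $u$ has larger dimension. Near $u$ we thus have $\S^{(t)} \cup \Sigma_i \subset \S^{(s)}$. So $u$ is a peak of $\S^{(t)} \cup \Sigma_i$, which proves~\eqref{eq:skeleton:peel}.

Applying~\eqref{eq:skeleton:peel} $r-1$ times to~\eqref{eq:skeleton} gives $\S_{j,\lambda}^{(r-1)} \subset \S^{(r)}$. This set does not contain $\0$, so $\alpha(\U) \le j$.
\end{proof}

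\subsection{A family that attains the bound}

The rules of our extremal family are half-balls:
\[
\U(d,r,R) := \big\{ B_R \cap \H_v \,:\, v \in \R^d \text{ and } v_1 v_2 \cdots v_r \ne 0 \big\}.
\]
For each $i \le r$, every rule contains $e_i$ or $-e_i$. The stable cone is therefore $\T([r],1)$, and the resistance is $r$, by Lemma~\ref{lem:resistance} and Observation~\ref{obs:coordinates}. The main step is the supercritical case.

\begin{lemma}\label{lem:records}
The family $\U(k,1,R)$ has difficulty $\Omega(R^{k^2})$.
\end{lemma}

Call a primitive vector $\nu \in \Z^k$ \emph{good} if $\nu_1 > 0$, the set $B_R \cap \nu^\perp$ spans $\nu^\perp$, and $\< y,\nu \> = -1$ for some $y \in B_R$. We need to know that there are many good vectors. The number of hyperplanes spanned by subsets of $B_R$ was estimated by B\'ar\'any, Harcos, Pach and Tardos~\cite{BHPT}, and the following lemma is a variant of their bound.

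\begin{lemma}\label{lem:good}
If $k \ge 2$ and $R$ is sufficiently large, then $\sum_{\nu \text{ good}} \nu_1 = \Omega(R^{k^2-1})$.
\end{lemma}

\begin{proof}
Let $Q := \lfloor \delta R^{k-1} \rfloor$, where $\delta = \delta(k) > 0$ will be chosen later. There are $\Omega(Q^k)$ primitive vectors $\nu$ in the box $(Q,2Q]^k$.

Let $y \in \Z^k$ be primitive, with $|y_i| = \|y\|_\infty = m \le Q$. If $\< y,\nu \> = 0$, then $\nu_i$ is determined by the other coordinates of $\nu$, and these satisfy $\sum_{l \ne i} y_l \nu_l \equiv 0 \pmod m$. This congruence has $m^{k-2}$ solutions modulo $m$, so at most $(2Q)^{k-1}/m$ vectors in the box are perpendicular to $y$. There are $O(m^{k-1})$ choices of $y$ for each $m$. Summing over $m \le \eps Q^{1/(k-1)}$ gives a total of $O(\eps^{k-1} Q^k)$ vectors.

Fix a small $\eps = \eps(k) > 0$. Then for $\Omega(Q^k)$ primitive vectors $\nu$ in the box, the lattice $\Lambda := \nu^\perp \cap \Z^k$ has no non-zero vector shorter than $\eps Q^{1/(k-1)}$. This lattice has rank $k-1$ and covolume $\|\nu\| = O(Q)$. By Minkowski's second theorem, the product of its successive minima is $O(Q)$, so it contains $k-1$ linearly independent vectors of length $O(Q^{1/(k-1)})$. The set $\{ y \in \Z^k : \< y,\nu \> = -1 \}$ is a coset of $\Lambda$ in a hyperplane within distance $1$ of $\0$, so it too contains a vector of length $O(Q^{1/(k-1)})$. If $\delta$ is small enough, then all of these vectors lie in $B_R$, and $\nu$ is good. The sum is therefore $\Omega(Q^{k+1}) = \Omega(R^{k^2-1})$.
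\end{proof}

The idea of the next proof is that growth is confined to a fixed set of parallel lines, and that each good direction uses up its own share of the sites on those lines.

\begin{proof}[Proof of Lemma~\ref{lem:records}]
By Lemma~\ref{lem:supercritical}, it suffices to bound the size of a finite set $Z \subset \Z^k$ with infinite closure. Infect the sites of $[Z] \setminus Z$ one at a time, recording the rule used at each step. Let $N$ be the number of lines parallel to $e_1$ that meet $[Z] \setminus Z$. Every rule contains one of the two sets $\pm\{1,\dots,R\} e_1$. Considering the first new site on each of the $N$ lines, we obtain
\begin{equation}\label{eq:columns}
|Z| \ge RN.
\end{equation}
This proves the lemma if $k = 1$ or if $R$ is bounded. Otherwise, by Lemma~\ref{lem:good}, it suffices to show that $N \ge \sum_{\nu \text{ good}} \nu_1$.

For a good vector $\nu$, call a step a \emph{$\nu$-record} if it increases the maximum of $\< x,\nu \>$ over the infected sites $x$. The rule $X = B_R \cap \H_v$ used at such a step is contained in $\H_\nu$. For $y \in B_R \cap \nu^\perp$, neither $y$ nor $-y$ lies in $X$, so $\< y,v \> = 0$. These vectors $y$ span $\nu^\perp$, so $v$ is a positive multiple of $\nu$, and $X = B_R \cap \H_\nu$. This has two consequences. First, no step is a record for two different good vectors. Second, since $X$ contains a vector $y$ with $\< y,\nu \> = -1$, each $\nu$-record increases the maximum by exactly $1$.

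By~\eqref{eq:columns}, all coordinates but the first are bounded on $[Z]$. By symmetry, we may assume that the first is unbounded above. Let $h$ be large, and stop as soon as a site with first coordinate at least $h$ is infected. For the rest of the proof, $O(1)$ denotes a quantity that is bounded as $h \to \infty$. By this time there have been at least $\nu_1 h - O(1)$ $\nu$-records for each good $\nu$. Each record infects a site that lies on one of the $N$ lines and has first coordinate at least $-O(1)$. Hence
\[
h \sum_{\nu \text{ good}} \nu_1 \le Nh + O(1),
\]
and the claim follows on letting $h \to \infty$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:radius}]
Let $\U := \U(d,r,R)$ and $\F := \U(k,1,R)$. By Lemma~\ref{lem:records}, it suffices to show that $\alpha(\U) \ge \alpha(\F)$. Let $j < \alpha(\F)$. Then there exists $\lambda$ such that $\0 \notin [Z]_\F$ for every $Z \subset \Z^k \setminus B_\lambda$ with $|Z| \le j$.

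Let $u \in \T([d],k)$, and let $J$ be a set of $k$ indices at which $u$ vanishes. The subspace $E := \Span\{ e_i : i \in J \}$ misses $\H_u$. Identify $E$ with $\R^k$, keeping the coordinates in order. Since $\min J \le r$, the intersection of any rule of $\U$ with $E$ is a rule of $\F$. Therefore
\[
[\H_u \cup Z]_\U \cap E \subset [Z \cap E]_\F
\]
for every $Z \subset \Z^d$. It follows that the set $\S_{j,\lambda}$ of $\U$ contains $\T([d],k)$. By Observation~\ref{obs:coordinates}, we have $r(\S_{j,\lambda}) \ge d - k + 1 = r$, and so $\alpha(\U) > j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL}
M.~Aizenman and J.L.~Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.

\bibitem{BBMSupper}
P.~Balister, B.~Bollob\'as, R.~Morris, and P.~Smith, \emph{The critical length for growing a droplet}, Mem. Amer. Math. Soc., doi:10.1090/memo/1571; arXiv:2203.13808.

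\bibitem{BBMSsub}
P.~Balister, B.~Bollob\'as, R.~Morris, and P.~Smith, \emph{Subcritical monotone cellular automata}, arXiv:2203.01917.

\bibitem{BBMSlower}
P.~Balister, B.~Bollob\'as, R.~Morris, and P.~Smith, \emph{Universality for monotone cellular automata}, J. Eur. Math. Soc. (2025), doi:10.4171/JEMS/1666; arXiv:2203.13806.

\bibitem{BBPS}
P.~Balister, B.~Bollob\'as, M.~Przykucki, and P.~Smith, \emph{Subcritical $\mathcal{U}$-bootstrap percolation models have non-trivial phase transitions}, Trans. Amer. Math. Soc. \textbf{368} (2016), 7385--7411.

\bibitem{BBDM}
J.~Balogh, B.~Bollob\'as, H.~Duminil-Copin, and R.~Morris, \emph{The sharp threshold for bootstrap percolation in all dimensions}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2667--2701.

\bibitem{BHPT}
I.~B\'ar\'any, G.~Harcos, J.~Pach, and G.~Tardos, \emph{Covering lattice points by subspaces}, Period. Math. Hungar. \textbf{43} (2001), 93--103.

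\bibitem{BDMS}
B.~Bollob\'as, H.~Duminil-Copin, R.~Morris, and P.~Smith, \emph{Universality for two-dimensional critical cellular automata}, Proc. Lond. Math. Soc. \textbf{126} (2023), 620--703.

\bibitem{BSU}
B.~Bollob\'as, P.~Smith, and A.~Uzzell, \emph{Monotone cellular automata in a random environment}, Combin. Probab. Comput. \textbf{24} (2015), 687--722.

\bibitem{CMRT}
N.~Cancrini, F.~Martinelli, C.~Roberto, and C.~Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008), 459--504.

\bibitem{CC}
R.~Cerf and E.~Cirillo, \emph{Finite size scaling in three-dimensional bootstrap percolation}, Ann. Probab. \textbf{27} (1999), 1837--1850.

\bibitem{CM}
R.~Cerf and F.~Manzo, \emph{The threshold regime of finite volume bootstrap percolation}, Stochastic Process. Appl. \textbf{101} (2002), 69--82.

\bibitem{CLR}
J.~Chalupa, P.L.~Leath, and G.R.~Reich, \emph{Bootstrap percolation on a Bethe lattice}, J. Phys. C \textbf{12} (1979), L31--L35.

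\bibitem{FSS}
L.~Fontes, R.~Schonmann, and V.~Sidoravicius, \emph{Stretched exponential fixation in stochastic Ising models at zero temperature}, Comm. Math. Phys. \textbf{228} (2002), 495--518.

\bibitem{GG}
J.~Gravner and D.~Griffeath, \emph{First passage times for threshold growth dynamics on $\mathbb{Z}^2$}, Ann. Probab. \textbf{24} (1996), 1752--1778.

\bibitem{Harris}
T.E.~Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 13--20.

\bibitem{HM}
I.~Hartarsky and T.R.~Mezei, \emph{Complexity of 2D bootstrap percolation difficulty: algorithm and NP-hardness}, arXiv:1809.01525.

\bibitem{HS}
I.~Hartarsky and R.~Szab\'o, \emph{Subcritical bootstrap percolation via Toom contours}, Electron. Commun. Probab. \textbf{27} (2022), 13pp.

\bibitem{Hol}
A.E.~Holroyd, \emph{Sharp metastability threshold for two-dimensional bootstrap percolation}, Probab. Theory Related Fields \textbf{125} (2003), 195--224.

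\bibitem{Sch}
R.~Schonmann, \emph{On the behavior of some cellular automata related to bootstrap percolation}, Ann. Probab. \textbf{20} (1992), 174--193.

\end{thebibliography}

\end{document}
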